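# Compositions of two Temperley–Lieb subfactors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu proved that an $A_4$ subfactor has exactly four compositions with an $A_3$ subfactor and exactly four with an $A_4$ subfactor. We treat every pair of Temperley–Lieb standard invariants. There are infinitely many compositions exactly when both principal graphs are of type $A_{\rm odd}$. In all other cases we list the compositions, and their number is between 2 and 7. We also prove that two distinct simple non-pointed unitary tensor categories can only generate their free product or their Deligne product, unless both are the Fibonacci category.

## 1. Introduction

Let $TL(\delta)$ be the Temperley–Lieb subfactor planar algebra. Either $\delta=2\cos\frac{\pi}{m+1}$ with $m\ge3$ and the principal graph is $A_m$, or $\delta\ge2$ and it is $A_\infty$. Call $TL(\delta)$ *odd* if its graph is $A_m$ with $m$ finite and odd.

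A *composition* of $TL(\delta_1)$ with $TL(\delta_2)$ is the standard invariant of a chain of II$_1$ factors $N\subset P\subset M$ whose two steps have these planar algebras. By this we mean the planar algebra of $N\subset M$ together with the biprojection of $P$. Equivalently, it is a unitary tensor category generated by given copies of the two even parts (§2). The problem is symmetric in the two factors.

### Previous results

- The tensor product and the Bisch–Jones free product [BJ] always exist. The pair $(A_3,A_3)$ has infinitely many compositions, coming from dihedral groups [BH, IMP].
- Liu [L] proved that $(A_3,A_4)$ and $(A_4,A_4)$ each have exactly four compositions. Izumi, Morrison and Penneys [IMP] independently proved part of this. Liu notes that the composition of two Temperley–Lieb planar algebras is not understood in general.
- Edie-Michell [EM, §3] raised the problem of the finite-depth compositions for $(A_{2N},A_{2N})$ and described it as "completely out of reach".
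- The strongest extensions I know are due to He and Liu. They classify the categories generated by finitely many Fibonacci objects [HL1], and the finite composites of the Fibonacci category $\mathrm{Fib}$ with pointed categories [HL2]. Among Temperley–Lieb pairs, these hypotheses again cover only $(A_4,A_4)$ and $(A_3,A_4)$.

### New results

**Theorem 1.** *Two odd Temperley–Lieb planar algebras have infinitely many compositions. If the first factor is not odd, the number of compositions is exactly as follows.*

| Second factor | First factor $A_4$ | First factor $A_6,A_8,\dots$, or any $\delta\ge2$ |
|---|---|---|
| not odd, $\delta_2\neq\delta_1$ | 2 | 2 |
| $\delta_2=\delta_1$ | 4 (Liu) | 3 |
| $A_3$ | 4 (Liu) | 3 |
| $A_5$ | 7 | 5 |
| $A_9$ | 6 | 4 |
| $A_7$, or $A_l$ with $l\ge11$ odd | 5 | 4 |

*Explicitly, let $\mathcal A,\mathcal B$ be the two even parts and let $\mathcal D=\mathrm{Vec}_{\mathbb Z/2}$. Let $\mathcal F(W)$ be the Fibonacci category of a Coxeter group $W$ (§2). The compositions are the following.*

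*(a) If the second factor is not odd: $\mathcal A\boxtimes\mathcal B$ and $\mathcal A*\mathcal B$; also $\mathcal A$ itself if $\delta_1=\delta_2$; also $\mathcal F(S_3)$ if $\mathcal A$ and $\mathcal B$ are both $\mathrm{Fib}$.*

*(b) If the second factor is $A_3$: $\mathcal A\boxtimes\mathcal D$, $\mathcal A*\mathcal D$ and $(\mathcal A\boxtimes\mathcal A)\rtimes\mathbb Z/2$; also $\mathcal F(S_3)\rtimes\mathbb Z/2$ if $\mathcal A=\mathrm{Fib}$.*

*(c) If the second factor is $A_l$ with $l\ge5$ odd: $\mathcal A\boxtimes\mathcal B$; the amalgamated free product $\mathcal E*_{\mathcal D}\mathcal B$ for each $\mathcal E$ in (b); and the categories of bimodules over $1\oplus\sigma$, for $\sigma$ an involution of the acting group, in*

- *$\mathcal A^{\boxtimes3}\rtimes S_3$, if $l=5$;*
- *$\mathcal F(\widetilde S_3)\rtimes S_3$, if $l=5$ and $\mathcal A=\mathrm{Fib}$, where $\widetilde S_3$ is the affine symmetric group;*
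- *$\mathcal F(S_4)\rtimes\mathbb Z/2$, if $l=9$ and $\mathcal A=\mathrm{Fib}$.*

The proof rests on two general theorems. Call a unitary tensor category *simple* if it is not pointed and has no proper nontrivial tensor subcategory. It may have infinitely many simple objects.

**Theorem 2.** *A unitary tensor category generated by two distinct simple subcategories $\mathcal A,\mathcal B$ is $\mathcal A*\mathcal B$, $\mathcal A\boxtimes\mathcal B$, or $\mathcal F(S_3)$. The last occurs only when both are $\mathrm{Fib}$.*

Say that $x$ *normalizes* $\mathcal A$ if for every simple $a\in\mathcal A$ there is a simple $a'\in\mathcal A$ with $a\otimes x\cong x\otimes a'$.

**Theorem 3.** *Let $\mathcal A$ be a simple subcategory of a unitary tensor category, and let $\mathcal B$ be any subcategory not containing $\mathcal A$. If $\mathcal A$ and $\mathcal B$ are not free, then one of the following holds.*

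1. *Some nontrivial simple object of $\mathcal B$ normalizes $\mathcal A$.*
2. *For some invertible $x\in\mathcal B$, we have $x\mathcal A\bar x\neq\mathcal A$, and the objects of these two subcategories commute.*
3. *$\mathcal A$ is generated by a Fibonacci object $\tau$, and $\tau\rho\tau\cong\rho\tau\rho$ for a Fibonacci object $\rho\not\cong\tau$. Here either $\rho\in\mathcal B$, or $\rho=x\tau\bar x$ with $x\in\mathcal B$ invertible.*

As in [L, IMP], we study a shortest relation by Frobenius reciprocity. The main new point is that such a relation is mirror symmetric about each of its $\mathcal A$-letters, while each such letter can be varied freely. These two properties are rarely compatible.

Liu's theorem is an input. The results of [HL1] beyond Liu's theorem are needed only for the last two items of (c). When both factors are odd, we do not list the infinitely many compositions.

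## 2. Conventions and quoted results

"Category" means rigid C\*-tensor category with simple unit. Subcategories are full and closed under products, duals, sums and summands.

We write $xy$ for the tensor product, $x=y$ for isomorphism of objects, and $x\subset y$ for a summand. We put $\langle x,y\rangle=\dim\mathrm{Hom}(x,y)$. The set of nontrivial simple objects of $\mathcal A$ is $\mathcal A^\times$, and $\mathcal A\vee\mathcal B$ is the subcategory generated by $\mathcal A$ and $\mathcal B$. A simple category has no nontrivial invertible objects.

### Temperley–Lieb categories

The even part $\mathcal T$ of $TL(\delta)$ has simple objects $X_0=1,X_2,X_4,\dots$, with the Clebsch–Gordan rules. For $A_m$ these are truncated at level $k=m-1$. We use the following standard facts.

**(T1)** In the non-odd case $\mathcal T$ is simple, determines $\delta$, and has simple objects of pairwise different dimensions. It is $\mathrm{Fib}$ exactly for $A_4$.

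**(T2)** In the odd case $h=X_k$ generates a copy $\mathcal D$ of $\mathrm{Vec}_{\mathbb Z/2}$, and $hX_j=X_jh=X_{k-j}$. Every simple $b\notin\mathcal D$ is non-invertible, satisfies $b\subset X_2b$, and generates $\mathcal T$.

**(T3)** Let $m\geq 4$ or $\delta\ge2$, and put $x=X_2$. The morphisms between powers of $x$ are generated by isometries $r:1\to xx$ and $t:x\to xx$ and their adjoints. Moreover $t^*$ is a nonzero multiple of $(r^*\otimes1)(1\otimes t)$.

If a tensor autoequivalence $\Phi$ fixes the class of $x$, exactly one isomorphism $\Phi(x)\cong x$ carries $\Phi(t)$ to $t$. It then also respects $t^*$, $r^*$ and $r$. So $\Phi$ is uniquely isomorphic to the identity, unitarily if $\Phi$ is unitary. The category $\mathrm{Vec}_{\mathbb Z/2}$ also has no nontrivial autoequivalence.

**(T4)** Suppose $4\mid k$, and let $Q=1\oplus h$ be the group algebra. The $Q$-modules form a tensor category $\mathcal T_0$, the even part of $D_{k/2+2}$ [KO]. The free module functor is a tensor functor sending $h$ to $1$, so $h$ fixes every $Q$-module.

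The simple objects of $\mathcal T_0$ are the images of the $X_j$ with $j<k/2$, and the two halves $f_\pm$ of $X_{k/2}$. The $Q$-bimodules form the crossed product $\mathcal T_0\rtimes\langle\sigma\rangle$ [N], where the involution $\sigma$ exchanges $f_\pm$. Moreover:

- for $k=4$, $\mathcal T_0=\mathrm{Vec}_{\mathbb Z/3}$ and the crossed product is $\mathrm{Vec}_{S_3}$;
- for $k=8$, $\mathcal T_0=\mathrm{Fib}\boxtimes\mathrm{Fib}$, with Fibonacci objects $f_\pm$;
- for $k\ge12$, all nontrivial simple objects of $\mathcal T_0$ have dimension greater than 2.

### Compositions as categories

We use the usual dictionary; see [IMP, §1.1]. A chain $N\subset P\subset M$ gives two Q-systems of $P$–$P$ bimodules. The category $\mathcal C$ they generate, together with these Q-systems, is equivalent data to the standard invariant of the chain. All such data are realized by subfactors [P].

By (T3), an embedding of $\mathcal T$ is determined by the image of $X_2$. A composition is therefore a category $\mathcal C=\mathcal A\vee\mathcal B$, with $\mathcal A,\mathcal B$ copies of the two even parts, up to unitary equivalence preserving the two objects $X_2$.

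### Fibonacci objects

A *Fibonacci object* satisfies $\tau^2=1\oplus\tau$. A non-pointed category with two simple objects is $\mathrm{Fib}$ [O1].

**Theorem F** ([L] for two generators; [HL1, Theorem 1.3 and Corollary 1.7] in general). *Categories generated by finitely many distinct Fibonacci objects $\tau_s$ are classified, up to tensor equivalence preserving the generators, by Coxeter matrices with off-diagonal entries in $\{2,3,\infty\}$. The entry $m_{ss'}$ is the least length at which the two alternating products of $\tau_s,\tau_{s'}$ are isomorphic. Every such matrix is realized by a unitary category $\mathcal F(W)$. Its simple objects are indexed by the Coxeter group $W$, and are the products of generators along reduced expressions.*

## 3. Shortest relations

Let $\mathcal E,\mathcal B\subset\mathcal C$ be subcategories, called the *factors*. Assume that $\mathcal D=\mathcal E\cap\mathcal B$ is trivial or is generated by an invertible object $h$ of order two.

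A *letter* is a simple object of a factor that is not in $\mathcal D$. A *word* is a product of letters taken alternately from the two factors. The words of length zero are the simple objects of $\mathcal D$. Multiplying a word by $h$ gives a word of the same length and type.

The factors are *free over $\mathcal D$* if no word of positive length contains $1$. In that case put $n=\infty$.

Otherwise consider a shortest word of positive length containing $1$. Its length is not 1 or 2. Its length is not odd, since we could move the last letter to the front, decompose its product with the first, and obtain a shorter such word. So the length is $2n$ with $n\ge2$.

**Lemma 3.1.**

*(a) If words of lengths $i,j$ with $i+j<2n$ have a common summand, then $i=j$. If $i>0$, they begin in the same factor.*

*(b) Let $x,x'$ be simple objects of one factor. Let $P,P'$ be simple summands of words of length less than $n$ that do not begin with a letter of that factor. Then*
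$$\langle xP,x'P'\rangle=\sum_{d\in\mathrm{Irr}\,\mathcal D}\langle xd,x'\rangle\,\langle P,dP'\rangle .$$

*Proof.* By Frobenius reciprocity,
$$\langle xP,x'P'\rangle=\sum_z\langle xz,x'\rangle\langle P,zP'\rangle,$$
where $z$ runs over the simple objects of the factor. If $z\notin\mathcal D$, then $\bar PzP'$ is a summand of a word of positive length less than $2n$, so the term vanishes. This proves (b).

For (a), call the words $w,w'$. If one has length zero or they begin in different factors, then $\bar ww'$ is a word containing $1$, so $i+j=0$. Otherwise the computation above removes their first letters, and we use induction. ∎

**Lemma 3.2.** *Let $\mathcal X,\mathcal Y$ be subcategories, and let $P$ be an object such that $zP$ is simple for all simple $z\in\mathcal X$.*

*(a) The simple $z\in\mathcal X$ with $zP\subset Py$ for some $y\in\mathcal Y$ are the simple objects of a subcategory $\mathcal X_P$.*

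*(b) Let $u\subset Pc$ be simple, with $c\in\mathcal Y$. Every simple $z\in\mathcal X$ with $u\subset zu$ lies in $\mathcal X_P$.*

*Proof.* If $z_iP\subset Py_i$ and $z\subset z_1z_2$, then $zP\subset Py_1y_2$. Closure under duals follows from $\langle\bar zP,P\bar y\rangle=\langle Py,zP\rangle$ and the simplicity of $\bar zP$. For (b), we have $0\ne\langle zPc,Pc\rangle=\langle zP,Pc\bar c\rangle$. ∎

## 4. Mirror symmetry and the proof of Theorem 3

In this section assume $n<\infty$ and the following.

**(H)** $\mathcal E=\mathcal A\vee\mathcal D$ with $\mathcal A$ simple. If $\mathcal D$ is nontrivial, then $h$ commutes with every simple object of $\mathcal A$ and of $\mathcal B$, and multiplication by $h$ fixes none of them.

Write $u\sim v$ if $v=du$ for some simple $d\in\mathcal D$. By Lemma 3.1(b) and induction, words of length at most $n$ are simple and are not fixed by $h$. Two such words of the same length and type are equivalent only if their corresponding letters are equivalent.

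A *relation* is a sequence of letters $(w_i)_{i\in\mathbb Z/2n}$, in $\mathcal E$ for even $i$ and in $\mathcal B$ for odd $i$, whose product has a summand in $\mathcal D$. Relations exist by the definition of $n$. Since $h$ commutes with all words, the condition is equivalent, for any $j$, to
$$w_jw_{j+1}\cdots w_{j+n-1}\sim\bar w_{j-1}\bar w_{j-2}\cdots\bar w_{j-n}.\tag{1}$$
So any $n$ consecutive letters of a relation determine the others up to $\sim$.

**Lemma 4.1.** *Let $(w_i)$ be a relation and let $w_j$ lie in the factor $\mathcal X$. There is a subcategory $\mathcal X'\subset\mathcal X$, containing $\mathcal D$ and $\bar w_jw_j$, with the following property. For every letter $z\in\mathcal X'$ there is a relation $(w'_i)$ with*
$$w'_j=z,\qquad w'_{j+i}=w_{j+i},\qquad w'_{j-i}=\bar w_{j+i}\qquad(0<i<n).$$

*Proof.* Put $P=w_{j+1}\cdots w_{j+n-1}$, and let $\mathcal Y$ be the factor containing $w_{j+n}$. Take $\mathcal X'=\mathcal X_P$ from Lemma 3.2. It contains $\mathcal D$ because $hP=Ph$.

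By (1), the simple object $u=Pw_{j+n}$ is isomorphic to a word beginning with $\bar w_j$. If $z\subset\bar w_jw_j$ is simple, then $\bar w_j\subset z\bar w_j$. Hence $u\subset zu$, and $z\in\mathcal X'$.

For a letter $z\in\mathcal X'$, choose a simple $y\in\mathcal Y$ with $zP\subset Py$. By Lemma 3.1(a), $y\notin\mathcal D$. Then $zP\bar y\bar P$ is the required relation. ∎

If $j$ is even, then $\bar w_jw_j$ has a summand in $\mathcal A^\times$, so $\mathcal X'=\mathcal E$. Taking first $z=w_j$ and then arbitrary $z$, we obtain two properties of every relation.

**(M)** For even $j$ and $0<i<n$, we have $w_{j-i}\sim\bar w_{j+i}$.

**(V)** For even $j$, the letter $w_j$ can be replaced by any letter of $\mathcal E$, changing no other letter except $w_{j+n}$.

Put $x=w_1$. By (M), the $\mathcal B$-letters are alternately equivalent to $x$ and $\bar x$. By (M) and (1),
$$\dim w_0=\dim w_n.\tag{2}$$

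**Lemma 4.2.** *If $n\ge3$ and $x$ is not invertible, then $\mathcal A=\mathrm{Fib}$, and the objects $d$ and $dx$, for $d\in\mathrm{Irr}\,\mathcal D$, are the simple objects of a subcategory of $\mathcal B$.*

*Proof.* Apply Lemma 4.1 at $j=1$. The subcategory $\mathcal X'$ contains a letter, since $\bar xx\neq1$ and $h\not\subset\bar xx$.

For any letter $z\in\mathcal X'$, the new relation has $w'_1=z$. Since $n\geq3$, it has $w'_3=w_3$. Property (M) at position 2 gives $z\sim\bar w_3\sim x$. This proves the second assertion.

We may therefore take $z=x$. The two relations then agree at positions $1,\dots,n$, so $w_0\sim w_0'=\bar w_2$. This holds for every relation with $w_1=x$. By (V), we can vary $w_0$ while keeping $w_1$ and $w_2$. Hence $\mathcal A^\times$ has one element. ∎

**Lemma 4.3.** *Let $\mathcal A$ be simple and $\mathcal A\cap\mathcal B$ trivial. A simple $b\in\mathcal B$ normalizes $\mathcal A$ as soon as $ab=b'a'$ for some $a\in\mathcal A^\times$ and some simple $b'\in\mathcal B$, $a'\in\mathcal A$. The simple objects of $\mathcal B$ that normalize $\mathcal A$ are those of a subcategory.*

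*Proof.* Assume $b\ne1$. By Lemma 3.1(a), $a'$ and $b'$ are nontrivial. So $n=2$, and $(a,b,\bar a',\bar b')$ is a relation. Lemma 4.1 at $j=0$ shows that $b$ normalizes $\mathcal A$.

If $b\subset b_1b_2$ and both $b_i$ normalize $\mathcal A$, then the simple object $ab$ is contained in some $b_1b_2a'$, so it equals some $b'a'$. If $ab=ba'$, then $\bar a'\bar b=\bar b\bar a$. The first assertion now gives closure under products and duals. ∎

**Proof of Theorem 3.** The intersection $\mathcal D=\mathcal A\cap\mathcal B$ is trivial, so (H) holds. Choose a relation and put $x=w_1$. If $n=2$, Lemma 4.3 gives case 1. Assume $n\ge3$.

Suppose $x$ is not invertible. By Lemma 4.2, $\mathcal A=\mathrm{Fib}$ and $x$ is a Fibonacci object. The objects $\tau,x$ are not free, and they do not commute because $n\geq3$. Theorem F gives case 3.

Suppose $x$ is invertible. Then $x\mathcal A\bar x\ne\mathcal A$ because $n>2$, and $n$ is even by (2).

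If $\mathcal A=\mathrm{Fib}$, the relation reads $1\subset(\tau\rho)^{n/2}$ with $\rho=x\tau\bar x$. Theorem F gives case 2 or case 3.

Otherwise $\mathcal A^\times$ has at least two elements. By (M), $w_4=\bar w_0$ in every relation. If $n>4$, then (V) changes $w_0$ without changing $w_4$, which is impossible. So $n=4$, and the relation is
$$(a,\;x,\;a',\;\bar x,\;\bar a,\;x,\;\bar a',\;\bar x).$$
By (V), $a,a'\in\mathcal A^\times$ are arbitrary. By (1), $a$ commutes with $xa'\bar x$. This is case 2. ∎

## 5. From fusion rules to categories

### Amalgamated free products

For trivial $\mathcal D$ the next lemma is known [Y, V]. The idea of using module endofunctors for existence appears in [V].

**Lemma 5.1.** *Let $\mathcal E,\mathcal B$ be categories, each containing a copy of $\mathcal D$, where $\mathcal D$ is trivial or $\mathrm{Vec}_{\mathbb Z/2}$. There is a category $\mathcal E*_{\mathcal D}\mathcal B$ generated by $\mathcal E$ and $\mathcal B$ in which they are free over $\mathcal D$. It is unique up to unitary equivalence compatible with the two embeddings.*

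*Proof.* Consider planar string diagrams with strings labelled by simple objects of the factors, and coupons labelled by morphisms of either factor. They can be evaluated in any C\*-tensor category $\mathcal K$ that receives unitary tensor functors from $\mathcal E$ and $\mathcal B$ with identified restrictions to $\mathcal D$. The unit of $\mathcal K$ need not be simple.

Take a regular neighbourhood of the $\mathcal E$-coupons and of the strings labelled by $\mathcal E$-letters. Its boundary divides the diagram into $\mathcal E$-regions and $\mathcal B$-regions, and meets only $\mathcal D$-strings. An innermost boundary circle encloses a morphism of one factor between objects of $\mathcal D$. By fullness this is a morphism of $\mathcal D$, so the circle can be erased. Repeating this gives three facts.

1. A closed diagram evaluates to a scalar independent of $\mathcal K$.
2. A diagram whose boundary labels lie in one factor evaluates to a morphism of that factor. Here we assign a collar of the boundary to that factor.
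3. A diagram from $1$ to a word of positive length evaluates to zero. Indeed, once the circles are erased, some region is a disc meeting exactly one boundary letter. A letter has no nonzero morphism to an object of $\mathcal D$.

*Uniqueness.* Suppose the factors are free over $\mathcal D$. Diagrams decompose any product of objects of the factors into words. By Frobenius reciprocity and freeness, diagrams therefore span all morphism spaces between such products. Their inner products are universal by fact 1, and hence so are their linear relations.

*Existence.* If $\mathcal D=\mathrm{Vec}_{\mathbb Z/2}$, put $Q=1\oplus h$. Every semisimple unitary $\mathcal D$-module category is a sum of copies of $\mathcal D$ and $\mathcal D_Q$. Both occur in $\mathcal E\oplus\mathcal E_Q$ and in $\mathcal B\oplus\mathcal B_Q$. Sufficiently large infinite multiples of these two module categories are thus unitarily equivalent over $\mathcal D$. For trivial $\mathcal D$, use multiples of $\mathcal E$ and $\mathcal B$.

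Let $\mathcal K$ be the category of \*-endofunctors of this common module category. Keep only the products of objects of the factors, and the linear spans of the values of diagrams. By facts 1–3, the unit is simple, morphism spaces are finite-dimensional, and the factors are full and free over $\mathcal D$. Complete under sums and summands. ∎

### Deligne products

**Lemma 5.2.** *Let $\mathcal A$ be simple, let $\mathcal A\cap\mathcal B$ be trivial, and suppose $ab=ba$ for all simple $a\in\mathcal A$ and $b\in\mathcal B$. If $\mathcal A$ is a Temperley–Lieb even part, or if $\mathcal B$ is simple, then $\mathcal A\vee\mathcal B=\mathcal A\boxtimes\mathcal B$.*

*Proof.* The objects $ab$ are simple and distinct. For simple $b$, the functors $a\mapsto ab$ and $a\mapsto ba$ are therefore fully faithful with the same image. This gives a unitary tensor autoequivalence $\phi_b$ of $\mathcal A$, fixing all isomorphism classes, and natural unitaries $ab\to b\,\phi_b(a)$ compatible with products.

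In the Temperley–Lieb case $\phi_b$ is trivial by (T3), so $b$ has a unitary half-braiding with $\mathcal A$. In any case, composing with the rotated unitaries $\phi_b(a)\bar b\to\bar ba$ gives one on $b\bar b$.

Let $b,b'\in\mathcal B$ be any objects with unitary half-braidings $c,c'$. For simple $a$, define an operator $T_a$ on $\mathrm{Hom}(b,b')$ by
$$c'_a(1\otimes v)c_a^*=T_a(v)\otimes1 .$$
Then $T_1=1$, and $T_z=T_aT_{a'}$ whenever $z\subset aa'$. So the $z$ with $T_z=1$ form a subcategory containing every $a\bar a$. This subcategory is $\mathcal A$. Hence every morphism $b\to b'$ respects the half-braidings.

It follows that half-braidings are unique, and pass to summands as well as to products. Under either hypothesis, all objects of $\mathcal B$ thus have natural and multiplicative unitary half-braidings. These make $a\boxtimes b\mapsto ab$ a unitary tensor equivalence. ∎

If $\mathcal A$ is a non-odd Temperley–Lieb even part, an object normalizing $\mathcal A$ commutes with every object of $\mathcal A$. This follows by comparing dimensions, using (T1).

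### Crossed products

**Lemma 5.3.** *Let $\mathcal C_0$ be $\mathcal F(W)$, or a finite Deligne power of a non-odd Temperley–Lieb even part. Let $x_s$, $s\in S$, be its generators. In the second case put $m_{ss'}=2$ for $s\neq s'$.*

*(a) A generator-preserving tensor equivalence between two such categories is isomorphic to a unitary one. Any two such equivalences are uniquely isomorphic.*

*(b) Let a finite group $G$ act on $S$, preserving the $m_{ss'}$. There is exactly one category generated by $\mathcal C_0$ and a copy of $\mathrm{Vec}_G$ with $gx_s\bar g=x_{gs}$. We denote it by $\mathcal C_0\rtimes G$.*

*Proof.* (a) Each braid relation has the form $x_sP=Px_{s'}$ with $P$ simple, where possibly $s'=s$. The space $\mathrm{Hom}(x_sP,Px_{s'}x_{s'})$ is one-dimensional. So there is exactly one isomorphism $U:x_sP\to Px_{s'}$ with
$$(U\otimes1)(1\otimes U)(t_s\otimes1)=(1\otimes t_{s'})\,U .$$
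It is unitary, because $t_s$ and $t_{s'}$ are isometries.

The morphisms $r_s,t_s,U$ and their adjoints generate all morphisms between products of generators. For a Deligne power, use the $U$ to sort the factors and apply (T3). For $\mathcal F(W)$, Tits' solution of the word problem shows that these morphisms decompose every product into chosen reduced expressions, which are distinct simple objects.

Given an equivalence $\Phi$, (T3) provides unique isomorphisms $\Phi(x_s)\cong x_s$ respecting $r_s,t_s$ and their adjoints. By the uniqueness of $U$, they also respect $U$ and $U^*=U^{-1}$. Thus $\Phi$ is determined on all morphisms and preserves adjoints.

(b) Each permutation is realized by an autoequivalence, by Theorem F or by permuting Deligne factors. By (a), the permutation action lifts to a unique unitary action, and we form the crossed product.

Conversely, consider any category as in (b). Since $\mathcal C_0$ has no nontrivial invertible objects, the objects $cg$, for $c\in\mathrm{Irr}\,\mathcal C_0$ and $g\in G$, are simple and distinct. So the category is the crossed product for the conjugation action. ∎

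## 6. The cases with no odd factor, an $A_3$ factor, or two odd factors

**Proof of Theorem 2.** If $\mathcal A,\mathcal B$ are free, apply Lemma 5.1. Otherwise apply Theorem 3. Case 2 is impossible because $\mathcal B$ has no nontrivial invertible objects. In case 3 both categories are $\mathrm{Fib}$, and Theorem F with Lemma 5.3(a) gives $\mathcal F(S_3)$.

In case 1, all simple objects of $\mathcal B$ normalize $\mathcal A$, by Lemma 4.3. For $a\in\mathcal A^\times$ and $b\in\mathcal B^\times$ we therefore have a relation $(a,b,\bar a',\bar b)$. Property (M), with the roles of the factors exchanged, gives $a'=a$. Now apply Lemma 5.2. ∎

Theorem 2 and (T1) give Theorem 1(a). Theorem 1(b) follows from Theorem 3 with $\mathcal B=\mathcal D$, together with Theorem F and Lemmas 5.1–5.3. In both lists, the compositions are distinguished by their fusion rules.

Now suppose both factors are odd, with involutions $g\in\mathcal A$ and $h\in\mathcal B$. For $j\ge2$, let $\Gamma=\langle g,h\rangle$ be dihedral of order $2j$. By Lemma 5.1,
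$$(\mathcal A*_{\langle g\rangle}\mathrm{Vec}_\Gamma)*_{\langle h\rangle}\mathcal B$$
is a composition in which $gh$ has order $j$. So there are infinitely many compositions.

## 7. One odd factor: proof of Theorem 1(c)

Let $\mathcal C=\mathcal A\vee\mathcal B$, with $\mathcal A$ non-odd and $\mathcal B$ of even level $k=l-1\ge4$. Let $\mathcal D\subset\mathcal B$ be generated by $h=X_k$, and put $\mathcal E=\mathcal A\vee\mathcal D$.

The category $\mathcal E$ is in list (b), so it has a $\mathbb Z/2$-grading in which $h$ is odd. The category $\mathcal B$ has no nontrivial grading, since $X_2\subset X_2X_2$. Hence $\mathcal B\not\subset\mathcal E$, and (T2) gives $\mathcal E\cap\mathcal B=\mathcal D$. We use the notation of §3.

### 7.1. The case $h\mathcal Ah\ne\mathcal A$

**Proposition 7.1.** *If $h\mathcal Ah\neq\mathcal A$, then $\mathcal C=\mathcal E*_{\mathcal D}\mathcal B$.*

*Proof.* Put $\mathcal E_0=\mathcal A\vee h\mathcal Ah$. By Theorem 2, every nontrivial simple object of $\mathcal E_0$ is a product of nontrivial simple objects of $\mathcal A$ and $h\mathcal Ah$. In particular $h\notin\mathcal E_0$, and $\mathcal E=\mathcal E_0\oplus\mathcal E_0h$.

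Let $W_j(\mathcal X)$ be the set of simple summands of words of length $j$ beginning in the factor $\mathcal X$, with $W_0(\mathcal X)=\mathrm{Irr}\,\mathcal D$. Let $j<n$ and $P,P'\in W_j(\mathcal B)$. For simple $e,e'\in\mathcal E_0$, Lemma 3.1(b) gives
$$\langle eP,e'P'\rangle=\delta_{e,e'}\,\delta_{P,P'} .$$
For $a\in\mathcal A^\times$ we have $haP=(hah)(hP)$ and $hah\ne a$. Therefore
$$haP\ne aP'.\tag{3}$$

Suppose $n<\infty$. We derive a contradiction in three steps.

*Step 1.* Cutting a shortest word containing $1$ in half gives an object $u\in W_n(\mathcal E)\cap W_n(\mathcal B)$. Write $u=eP_1$ with $e\in\mathcal E_0^\times$ and $P_1\in W_{n-1}(\mathcal B)$. After exchanging $\mathcal A$ and $h\mathcal Ah$ if necessary, $e$ is a product beginning with some $a_0\in\mathcal A^\times$. Choose $a\in\mathcal A^\times$ with $a\subset a_0\bar a_0$. Then $u\subset au$.

We also have $u\subset Pc$, where $P\in W_{n-1}(\mathcal B)$ and $c$ is the last letter of a word of length $n$ beginning in $\mathcal B$. By Lemma 3.2, the simple object $v=aP$ is contained in $Pc'$ for some simple $c'$ in the factor of $c$. By Lemma 3.1(a), $c'\notin\mathcal D$. Hence $v\in W_n(\mathcal B)$. Moreover $hv\ne v$ by (3).

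*Step 2.* We show that $v\subset X_2v$. Write $v\subset bR_1$, with $b$ a letter of $\mathcal B$ and $R_1\in W_{n-1}(\mathcal E)$. By Lemma 3.1(b), $bR_1$ is simple unless $bh=b$ and $hR_1=R_1$.

In that exceptional case $4\mid k$, and the internal endomorphism algebra of $R_1$ in $\mathcal B$ is $Q=1\oplus h$. So $R_1$ generates the $\mathcal B$-module category of $Q$-modules. By (T4), $h$ fixes all its objects, contradicting $hv\ne v$.

Thus $v=bR_1$, and $v\subset X_2v$ by (T2).

*Step 3.* Write $P\subset P_2c_2$, with $P_2\in W_{n-2}(\mathcal B)$ and $c_2$ the last letter of a word of length $n-1$ beginning in $\mathcal B$. Let $\mathcal Y$ be the factor of $c_2$, and put $R=aP_2\in W_{n-1}(\mathcal E)$. By (3), $hR\neq R$. So $zR$ is simple for every simple $z\in\mathcal B$, by Lemma 3.1(b).

Since $v\subset Rc_2$, Step 2 and Lemma 3.2 give $X_2\in\mathcal B_R$. Hence $\mathcal B_R=\mathcal B$, and $hR\subset Rc_3$ for some simple $c_3\in\mathcal Y$.

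If $c_3$ were a letter, words of lengths $n-1$ and $n$ would have a common summand. So $c_3\in\mathcal D$, and $haP_2=a(P_2c_3)$. This contradicts (3).

Therefore $n=\infty$, and Lemma 5.1 applies. ∎

From now on $h\mathcal Ah=\mathcal A$, so $\mathcal E=\mathcal A\boxtimes\mathcal D$.

### 7.2. The case $k\equiv2\pmod4$

**Proposition 7.2.** *In this case $\mathcal C$ is $\mathcal E*_{\mathcal D}\mathcal B$ or $\mathcal A\boxtimes\mathcal B$.*

*Proof.* Hypothesis (H) holds. If $n=\infty$, apply Lemma 5.1.

If $n=2$, then (1) and Lemma 4.3 show that some letter of $\mathcal B$ normalizes $\mathcal A$. That letter generates $\mathcal B$. Lemmas 4.3 and 5.2 give $\mathcal C=\mathcal A\boxtimes\mathcal B$.

Suppose $3\le n<\infty$. Lemma 4.2 and (T2) force $\mathcal A=\mathrm{Fib}$ and $k=6$. We exclude this by formal codegrees, the tool used in [HL2] for two Fibonacci objects.

Put $x=X_2$, so that $x^2=1\oplus x\oplus hx$. Put
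$$\alpha=\dim\tau=\tfrac{1+\sqrt5}{2},\qquad\beta=\dim x=1+\sqrt2 .$$
By (2), $n=2q$ with $q\ge2$. The two alternating products of $\tau$ and $x$ of length $n$ are equivalent. Hence $\mathcal C$ has exactly $4n$ simple objects: the alternating products of length at most $n$, and their multiples by $h$.

The summand $h=1$ of the complexified fusion ring is therefore the Hecke algebra of the dihedral group of order $2n$. Its standard generators are $\alpha\tau$ and $\beta x$, with parameters $\alpha^2$ and $\beta^2$. The formal codegrees belonging to this summand are twice the Schur elements.

We have $\alpha\beta+(\alpha\beta)^{-1}=\sqrt{10}+1$ and $\alpha/\beta+\beta/\alpha=\sqrt{10}-1$. Define integer polynomials $p_j$ and $c_j$ by
$$p_j(z+z^{-1})=\frac{z^j-z^{-j}}{z-z^{-1}},\qquad c_j(z+z^{-1})=z^j+z^{-j}.$$
By the Kilmoyer–Solomon formulas [GP, Theorem 8.3.4], the Schur elements include
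$$(1+\alpha^2)(1+\beta^2)\sum_{i=0}^{q-1}(\alpha\beta)^{2i}=2\sqrt{10}\,(\alpha\beta)^q\,p_q(1+\sqrt{10}).$$
For $y=\zeta+\zeta^{-1}$ with $\zeta^n=1$ and $\zeta\neq\pm1$, they also include
$$\frac{n\,\bigl(\alpha\beta+(\alpha\beta)^{-1}-y\bigr)\bigl(\alpha/\beta+\beta/\alpha+y\bigr)}{4-y^2}=\frac{n\,(9+2y-y^2)}{4-y^2}.$$

By Ostrik's theorem [O2, Theorem 1.2], a formal codegree is an algebraic integer whose Galois conjugates are all associates of it.

*No prime $p\ge5$ divides $q$.* Otherwise take $\zeta$ of order $p$. The conjugates of $4-y^2=-(\zeta-\zeta^{-1})^2$ are associates, so the conjugates of $\gamma=9+2y-y^2$ are associates too. All of them exceed 1, so $\gamma$ is not a unit.

Choose a prime $\mathfrak p$ of $\mathbb Z[\zeta]$ containing $\gamma$, and hence all its conjugates. It does not lie over $p$, since that would give $y\equiv2$ and $\gamma\equiv9$. So the $(p-1)/2$ conjugates of $y$ are distinct modulo $\mathfrak p$, and they are all roots of $Y^2-2Y-9$. This forces $p=5$ and
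$$Y^2-2Y-9\equiv Y^2+Y-1\pmod{\mathfrak p}.$$
Then $\mathfrak p$ contains both 3 and 8, which is absurd.

*The case $q=2^i3^j$.* Put $y_\pm=1\pm\sqrt{10}$. The numbers $p_q(y_+)$ and $p_q(y_-)$ must be associates. Embed $\mathbb Z[\sqrt{10}]$ in the 3-adic integers with $\sqrt{10}\equiv-1\pmod9$. Then $y_+\equiv0$ and $y_-\equiv2\pmod 9$.

Note that $p_s(2)=s$, while $p_s(0)$ is $0$ for even $s$ and $\pm1$ for odd $s$. If $i=0$, then $j\ge1$. So $p_q(y_+)$ is a 3-adic unit and $p_q(y_-)$ is not, a contradiction.

If $i\ge1$, then $p_{2^i}(y_-)$ is a unit and $p_{2^i}(y_+)$ is not. We have $p_{3s}=p_s\,(c_s^2-1)$, and $c_s(y_\pm)^2-1\equiv3\pmod9$ for even $s$. So tripling an even index raises both valuations by exactly one. The valuations of $p_q(y_+)$ and $p_q(y_-)$ therefore differ, again a contradiction. ∎

### 7.3. The case $4\mid k$

Let $Q=1\oplus h$. For a subcategory $\mathcal X\supset\mathcal D$, let $\mathcal X'$ be the category of $Q$-bimodules in $\mathcal X$. Then $\mathcal D'$ is a copy of $\mathrm{Vec}_{\mathbb Z/2}$, generated by $\sigma$. By Morita duality [EGNO, §7.12], taking bimodules over $1\oplus\sigma$ recovers $\mathcal X$ from $\mathcal X'$.

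This gives an inclusion-preserving bijection between the subcategories of $\mathcal C$ containing $\mathcal D$ and those of $\mathcal C'$ containing $\mathcal D'$. In particular,
$$\mathcal C'=\mathcal E'\vee\mathcal B',\qquad\mathcal E'=\mathcal A\boxtimes\mathcal D',\qquad\mathcal B'=\mathcal B_0\rtimes\langle\sigma\rangle,$$
where $\mathcal B_0$ is as in (T4), and $a\in\mathcal A$ corresponds to the bimodule $aQ$. We need three observations.

**(i)** The data $(\mathcal C',\mathcal A,\mathcal B',\sigma)$ determine the composition. They determine $\mathcal E,\mathcal B\subset\mathcal C$. The subcategory $\mathcal A$ is generated by the objects $e\bar e$ with $e\in\mathcal E$ simple. The two objects $X_2$ are determined by the fusion rules, since $k\ne6$. Conversely, any category generated by $\mathcal A$ and $\mathcal B'$ in which $\sigma$ normalizes $\mathcal A$ comes from a composition, by Lemma 5.2 and duality.

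**(ii)** The factors $\mathcal E,\mathcal B$ are free over $\mathcal D$ if and only if $\mathcal E',\mathcal B'$ are free over $\mathcal D'$. Indeed, the underlying object of a word in $\mathcal E',\mathcal B'$ is a summand of a sum of words in $\mathcal E,\mathcal B$ of the same length. This proves one implication, and duality gives the other.

**(iii)** A nontrivial $\sigma$-invariant subcategory of $\mathcal B_0$ contains the image of some $X_j$ with $0<j\le k/2$. By (T2) it is all of $\mathcal B_0$. In particular $\mathcal A\not\subset\mathcal B_0$, because conjugation by $\sigma$ fixes every object of $\mathcal A$ but exchanges $f_\pm$.

Now apply Theorem 3 to $\mathcal A,\mathcal B_0\subset\mathcal C'$.

*Suppose they are free.* A word of positive length in $\mathcal E',\mathcal B'$ has the form $w$ or $w\sigma$, where $w$ is a word of the same length in $\mathcal A,\mathcal B_0$. The object $w$ is simple, and it is either non-invertible or in $\mathcal B_0^\times$. So it is neither $1$ nor $\sigma$. By (ii), $\mathcal C=\mathcal E*_{\mathcal D}\mathcal B$.

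*Case 1.* The objects of $\mathcal B_0$ normalizing $\mathcal A$ give a nontrivial $\sigma$-invariant subcategory. By (iii), $\mathcal A$ commutes with all objects of $\mathcal B'$. Applying this to the bimodule $QbQ$, for simple $b\in\mathcal B$, gives
$$a(b\oplus hb)=(b\oplus hb)a\quad\text{in }\mathcal C .$$
By Lemma 4.3, $b$ normalizes $\mathcal A$. By Lemma 5.2, $\mathcal C=\mathcal A\boxtimes\mathcal B$.

*Cases 2 and 3.* These require a nontrivial invertible object or a Fibonacci object in $\mathcal B_0$. By (T4), $k$ is 4 or 8.

Let $k=4$. Then $\mathcal B'=\mathrm{Vec}_{S_3}$, and $\mathcal A$ has three distinct conjugates, which $S_3$ permutes 2-transitively.

- In case 2 the conjugates commute pairwise. The only simple subcategories of $\mathcal A\boxtimes\mathcal A$ are its two factors, so the third conjugate meets the product of the other two trivially. By Lemma 5.2, the three generate $\mathcal A^{\boxtimes3}$.
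- In case 3 they are copies of $\mathrm{Fib}$, and each pair satisfies the braid relation of length three. By Theorem F they generate $\mathcal F(\widetilde S_3)$.

By Lemma 5.3, $\mathcal C'$ is respectively $\mathcal A^{\boxtimes3}\rtimes S_3$ or $\mathcal F(\widetilde S_3)\rtimes S_3$.

Let $k=8$. Only case 3 can occur, with $\rho$ one of $f_\pm$. Conjugating by $\sigma$, we see that $\tau$ satisfies the braid relation of length three with both. Since $f_+$ and $f_-$ commute, the objects $f_+,\tau,f_-$ generate $\mathcal F(S_4)$. By Lemma 5.3, $\mathcal C'=\mathcal F(S_4)\rtimes\mathbb Z/2$.

Conversely, all three crossed products exist by Lemma 5.3. Each is generated by a copy of $\mathcal B'$ and a copy of $\mathcal A$ normalized by $\sigma$. For $k=8$, the subcategory generated by $\sigma$ and the two end nodes is $\mathcal B'$, by (T4) and Lemma 5.3(b). By (i), each crossed product gives exactly one composition.

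### 7.4. Counting

We have shown that every composition is in list (c), and that every member of the list exists. It remains to see that the members are distinct.

The amalgamated free products are distinguished from one another by the subcategory $\mathcal E$. In the remaining compositions, $\mathcal E$ and $\mathcal B$ are not free over $\mathcal D$; for the exceptional ones this follows from (ii). The exceptional compositions differ from $\mathcal A\boxtimes\mathcal B$ because $\mathcal B_0$ does not normalize $\mathcal A$. The two exceptional compositions for $(A_4,A_5)$ differ because only one has finitely many simple objects.

List (b) has four members if $\mathcal A=\mathrm{Fib}$ and three otherwise. Adding the Deligne product and the exceptional compositions gives the last three rows of the table. This completes the proof of Theorem 1. ∎
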